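\documentclass[11pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.3in, right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\hh{\hat{h}}
\def\Res{\operatorname{Res}}

\begin{document}

\title{Scalings and transcendental heights for endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question whether the canonical height of an endomorphism of $\P^k$ over a function field takes only rational values. For every $k\ge2$ and every degree $d\ge 2$, we exhibit an endomorphism and a point, both defined over $\Q(t)$, whose canonical height is transcendental. For a suitable fixed endomorphism, rationality of the height is undecidable. We also give a family of quadratic polynomial maps of $\C^2$ whose sum of Lyapunov exponents grows like $(49/12-1/\sqrt3)\log|t|^{-1}$. This answers in the negative a question of Favre. The proofs follow an orbit through the scales that it visits as the family degenerates.
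\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{s:introduction}

When a family of complex dynamical systems \emph{degenerates}, several of its invariants blow up at a well defined rate. This paper is about the arithmetic nature of two such rates: the \emph{canonical height} of a marked point and the growth of the \emph{Lyapunov exponents}.

Let $f$ be an endomorphism of $\P^k$ of degree $d\ge2$ defined over $\Q(t)$. A point $a\in\P^k(\Q(t))$ is a morphism $\P^1\to\P^k$, and its height $h(a)$ is the degree of this morphism. Following Call and Silverman \cite{CS}, the canonical height of $a$ is
$$\hh_f(a):=\lim_{n\to\infty}\frac{1}{d^n}\,h(f^{\circ n}(a)).$$
This number is also the total mass of the bifurcation measure of the pair $(f,a)$, see \cite{GV}.

The N\'eron--Tate height of an elliptic curve over a function field takes rational values, and one may ask whether $\hh_f$ does too. The question goes back at least to Chatzidakis and Hrushovski \cite{CH}, who worked with more general rational maps. It was taken up on $\P^1$ by DeMarco and Ghioca \cite{DG}. On $\P^1$, the height is rational for Latt\`es maps and for polynomials \cite{DG,Ingram}. DeMarco and Mavraki \cite{DM} showed that it is rational when $a$ lies in the non-Archimedean Fatou set at every place. In the other direction, DeMarco and Ghioca found irrational \emph{local} heights at points of a completion of the function field, but these points are not known to be algebraic. As far as we know, no irrational canonical height has been found for an endomorphism of a projective space over a function field of characteristic zero.

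Our first result shows that, from dimension two on, the height need not even be algebraic:

\begin{introtheorem}
\label{A}
For all $k\ge2$ and $d\ge2$, there exist an endomorphism $f$ of $\P^k$ of degree $d$ defined over $\Q(t)$ and a point $a\in\P^k(\Q(t))$ such that $\hh_f(a)$ is a Liouville number. In particular, $\hh_f(a)$ is transcendental. If $k\ge3$, one may take $f$ to be a polynomial map of $\A^k$ and $a\in\A^k(\Q(t))$.
\end{introtheorem}

For $k=d=2$, the example is
$$f([x:y:z])=[x(tx+z):y(ty+x):z(tz+y)],\qquad a=[1:1+t^3:t^4],$$
and
$$\hh_f(a)=4+2^{-1}+2^{-6}+2^{-12}+2^{-20}+2^{-35}+2^{-97}+\cdots.$$

Theorem~\ref{A} has a consequence for specializations. According to \cite[Theorem 4.1]{CS}, the ratio $\hh_{f_t}(a(t))/h(t)$ tends to $\hh_f(a)$ as the Weil height $h(t)$ of $t\in\overline\Q$ tends to infinity. Hence, in our examples, there is no $\Q$-divisor $D$ on $\P^1$ with
$$\hh_{f_t}(a(t))=h_D(t)+o(h(t)).$$
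Such a divisor exists, even with bounded error, for elliptic curves \cite{Tate}, for polynomials in one variable \cite{Ingram}, and for the points treated in \cite{DM}.

One might hope to describe the points at which rationality fails. Our second result rules out any effective description:

\begin{introtheorem}
\label{B}
There exists $k$ such that, for every $d\ge5$, some endomorphism $f$ of $\P^k$ of degree $d$ defined over $\Q(t)$ has the following property. No algorithm decides, given $a\in\P^k(\Q(t))$, whether $\hh_f(a)$ is rational.
\end{introtheorem}

There is a parallel question for Lyapunov exponents. Let $f_t$ be a family of endomorphisms of $\P^k(\C)$, holomorphic in a punctured disk and meromorphic at $t=0$. Denote by $L(f_t)$ the sum of the Lyapunov exponents of the measure of maximal entropy. Favre \cite{Favre} proved that, as $t\to0$,
$$L(f_t)=\lambda\log|t|^{-1}+o(\log|t|^{-1}),$$
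where $\lambda$ is the normalized Lyapunov exponent of the associated non-Archimedean map. In \cite[Problem 1]{Favre} he asked whether $\lambda$ is always rational. It is rational for polynomials in one variable, by Favre and Gauthier \cite{FG}. The answer is negative already for quadratic polynomials in two variables:

\begin{introtheorem}
\label{C}
For $t\in\C^*$, the map
$$f_t(w,z)=\bigl(t^{-2}(w-t)(w-t^{-1}),\ z^2+wz\bigr)$$
extends to an endomorphism of $\P^2(\C)$, and
$$\lim_{t\to0}\frac{L(f_t)}{\log|t|^{-1}}=\frac{49}{12}-\frac1{\sqrt3}.$$
\end{introtheorem}

Taking the product with the squaring map in further variables gives the same limit in every dimension $k\ge2$.

The method has a parallel in the work of Kiwi and Nie \cite{KN} on degenerating rational maps of $\P^1$, which builds on DeMarco \cite{DeMarco} and DeMarco and Faber \cite{DF}. Kiwi and Nie rescale the range of each iterate so that it has a non-constant limit. They factor these limits into \emph{transition maps} between consecutive scales. The limiting measure is then read off from the \emph{depths} of the holes, which obey a one-step recursion and are monotone after division by $d^n$. Their Structure Theorem \cite[Theorem 3.1]{KN} shows that, when enough consecutive transition maps have full degree, the scales line up in a chain and the normalized depths become stationary.

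We use their terminology, though none of their theorems, in families where all the scalings are diagonal. The scales then form a path in a lattice, and the height is a limit of normalized depths along that path. With more than one direction available, the path can spiral (Theorem~\ref{A}) or carry out a computation (Theorem~\ref{B}). It can also be driven by a second variable, and then it becomes a random walk (Theorem~\ref{C}).

Several other ingredients have a history. Computing orders of vanishing of subtraction-free maps by piecewise linear recursions is standard for cluster maps, see for instance \cite{FH}. The spiral is a non-Archimedean version of the heteroclinic cycle of May and Leonard \cite{ML}. Piecewise affine maps are well known to simulate machines \cite{KCG}. Bell, Diller and Jonsson \cite{BDJ} obtained a transcendental dynamical degree from an aperiodic orbit of valuations. Their map has points of indeterminacy, and their aperiodicity comes from an irrational rotation. Our maps are endomorphisms, so their dynamical degrees are integers.

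Our examples need at least two variables. We do not decide whether $\hh_f(a)$ can be irrational for a rational map of $\P^1$ over $\Q(t)$.

\subsection*{Outline}
In \S\ref{s:degenerate}, we introduce post-scalings for positive families and express the canonical height in terms of depths. In \S\ref{s:cycle}, we describe the scales visited by an orbit near a cycle of invariant lines and deduce Theorem~\ref{A}. Theorem~\ref{B} is proved in \S\ref{s:machines} and Theorem~\ref{C} in \S\ref{s:lyapunov}.

\section{Degenerate families}
\label{s:degenerate}

The height of $f^{\circ n}(a)$ falls short of its expected value by the degree of a common factor. In \S\ref{s:holes}, we give a condition ensuring that this factor is a power of $t$. In \S\ref{s:post}, we compute its exponent by means of post-scalings. The resulting formula for the canonical height is in \S\ref{s:formula}. Throughout, $\N=\{0,1,2,\dots\}$.

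\subsection{Holes and depths}
\label{s:holes}
A \emph{positive family} of degree $d\ge2$ and order $\ell\ge1$ is a tuple $F=(F_0,\dots,F_k)$ of forms of degree $d$ in $x_0,\dots,x_k$, with coefficients in $\N[t]$, such that
$$F_i=t^\ell x_i^d+(\text{terms of degree less than $\ell$ in $t$}).$$
The resultant $\Res F\in\Z[t]$ is not zero, because its leading coefficient is the resultant of $(x_0^d,\dots,x_k^d)$. Thus $F$ defines an endomorphism $f$ of $\P^k$ over $\Q(t)$. Given $t_0\in\C$, a \emph{hole} of $F_{t_0}$ is a nonzero vector $x\in\C^{k+1}$ with $F_{t_0}(x)=0$. Holes exist exactly when $t_0$ is a root of $\Res F$.

For a nonzero vector $b\in\Q[t]^{k+1}$, let $\deg b$ be the largest degree of its coordinates. The \emph{depth} of $b$ is the exponent of the largest power of $t$ dividing all its coordinates. A \emph{marked point} is a vector $a\in\Q[t]^{k+1}$ whose coordinates have no common root in $\C$. We use the same letter for its class in $\P^k(\Q(t))$, so that $h(a)=\deg a$.

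\begin{definition}
A marked point $a$ is \emph{admissible} if, for every root $t_0\ne0$ of $\Res F$, the vector $a(t_0)$ lies in a linear subspace $V\subset\C^{k+1}$ such that $F_{t_0}(V)\subset V$ and $V$ contains no hole of $F_{t_0}$.
\end{definition}

\begin{lemma}
\label{l:height}
Let $a$ be admissible and let $\delta_n$ be the depth of $F^{\circ n}(a)$. Then the greatest common divisor of the coordinates of $F^{\circ n}(a)$ is $t^{\delta_n}$, and
$$h(f^{\circ n}(a))=d^nh(a)+\ell\,\frac{d^n-1}{d-1}-\delta_n.$$
\end{lemma}

\begin{proof}
Let $t_0\in\C^*$. Either $F_{t_0}$ has no holes, or the orbit of $a(t_0)$ stays in a subspace without holes. In both cases $F_{t_0}^{\circ n}(a(t_0))\ne0$. This proves the first assertion.

If $b\in\Q[t]^{k+1}$ has leading vector $(\beta_0,\dots,\beta_k)\neq0$, then $F(b)$ has degree $d\deg b+\ell$ and leading vector $(\beta_0^d,\dots,\beta_k^d)$. Hence
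$$\deg F^{\circ n}(a)=d^nh(a)+\ell\,\frac{d^n-1}{d-1}.$$
Removing the common factor gives the formula.
\end{proof}

\subsection{Post-scalings}
\label{s:post}
A \emph{scale} is a vector $s\in\N^{k+1}$ with $\min_i s_i=0$. The corresponding \emph{scaling} is
$$A_s:=\operatorname{diag}(t^{s_0},\dots,t^{s_k}).$$
The \emph{weight} of a monomial $t^lx^\alpha$ at $s$ is $l+\alpha\cdot s$. Let $F^\sharp(s)_i$ be the least weight at $s$ of a monomial occurring in $F_i$, and put
$$u(s):=\min_iF^\sharp(s)_i,\qquad T(s):=F^\sharp(s)-u(s)\cdot(1,\dots,1).$$
Then $T(s)$ is again a scale. Also $0\le u(s)\le\ell$, since $F_i$ contains $t^\ell x_i^d$ and some $s_i$ vanishes.

By construction, the map
$$G_s:=t^{-u(s)}A_{T(s)}^{-1}\circ F\circ A_s$$
has coefficients in $\N[t]$, and none of its components vanishes identically at $t=0$. Its value $\varphi_s$ at $t=0$ is the \emph{transition map} from the scale $s$ to the scale $T(s)$. The components of $\varphi_s$ are nonzero forms with non-negative coefficients. Therefore,
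\begin{equation}
\label{eq:positive}
\varphi_s(\R_{>0}^{k+1})\subset\R_{>0}^{k+1}.
\end{equation}

We say that a marked point $a$ is \emph{positive at the scale $s$} if $A_s^{-1}a$ converges to a vector in $\R_{>0}^{k+1}$ as $t\to0$. The next lemma is the counterpart of the decomposition of limits of iterates in \cite[\S2.4]{KN}. Positivity keeps the orbit away from the holes of the transition maps.

\begin{lemma}
\label{l:decomposition}
Let $a$ be positive at the scale $s^{(0)}$, and put $s^{(n)}:=T^{\circ n}(s^{(0)})$. Define $\delta_0:=0$ and
\begin{equation}
\label{eq:depth}
\delta_{n+1}:=d\,\delta_n+u(s^{(n)}).
\end{equation}
Then, for all $n\ge1$, as $t\to0$,
$$t^{-\delta_n}A_{s^{(n)}}^{-1}\circ F^{\circ n}\circ A_{s^{(0)}}\to\varphi_{s^{(n-1)}}\circ\cdots\circ\varphi_{s^{(0)}}.$$
Moreover, $\delta_n$ is the depth of $F^{\circ n}(a)$.
\end{lemma}

\begin{proof}
By homogeneity and induction on $n$, the left hand side equals
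$$G_{s^{(n-1)}}\circ\cdots\circ G_{s^{(0)}}.$$
This is polynomial in $t$, and setting $t=0$ gives the first assertion. Now evaluate at $A_{s^{(0)}}^{-1}a$. By \eqref{eq:positive}, the vector $t^{-\delta_n}A_{s^{(n)}}^{-1}F^{\circ n}(a)$ converges to a vector with positive coordinates. So the $i$-th coordinate of $F^{\circ n}(a)$ vanishes at $t=0$ to order exactly $\delta_n+s^{(n)}_i$. The least of these orders is $\delta_n$.
\end{proof}

\subsection{Height formula}
\label{s:formula}
The canonical height is thus determined by the path of scales:

\begin{proposition}
\label{p:formula}
Let $F$ be a positive family of degree $d$ and order $\ell$. If $a$ is admissible and positive at the scale $s$, then
$$\hh_f(a)=h(a)+\sum_{n\ge0}\frac{\ell-u(T^{\circ n}(s))}{d^{n+1}}.$$
\end{proposition}

\begin{proof}
By \eqref{eq:depth}, the normalized depths $\delta_n/d^n$ are non-decreasing and converge to $\sum_n u(T^{\circ n}(s))/d^{n+1}$. Divide the formula of Lemma~\ref{l:height} by $d^n$ and let $n\to\infty$.
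\end{proof}

\section{Limiting dynamics near a cycle of lines}
\label{s:cycle}

Fix $d\ge2$ and write $e:=d-1$. In this section we study the positive family of order $1$ given by
\begin{equation}
\label{eq:family}
F=\bigl(x_0(tx_0^e+x_2^e),\ x_1(tx_1^e+x_0^e),\ x_2(tx_2^e+x_1^e)\bigr).
\end{equation}
The three coordinate lines are invariant. Each vertex of the triangle that they form is a fixed point with multipliers $1/t$ and $0$. An orbit near a vertex leaves it along one side and arrives much closer to the next vertex, where it therefore stays much longer. We make this precise in \S\ref{s:statement} and \S\ref{s:proof}, and prove Theorem~\ref{A} in \S\ref{s:A}.

\subsection{Statement of the Structure Theorem}
\label{s:statement}
Let $\rho(s_0,s_1,s_2):=(s_2,s_0,s_1)$ be the cyclic shift.

\begin{theorem}[Structure Theorem]
\label{t:structure}
For the family \eqref{eq:family}, let $s^{(n)}:=T^{\circ n}(0,0,4)$. There exist integers $4=m_0<m_1<\cdots$, with $m_{j+1}>m_j^2/4$, such that the times
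$$n_0:=0,\qquad n_{j+1}:=n_j+m_j+1$$
have the following properties:
\begin{enumerate}
\item $s^{(n_j)}=\rho^{\circ j}(0,0,m_j)$ for all $j\ge0$.
\item $u(s^{(n)})=0$ if $n=n_j$ for some $j$, and $u(s^{(n)})=1$ otherwise.
\item $n_{j+1}/n_j\to\infty$ as $j\to\infty$.
\end{enumerate}
\end{theorem}

\subsection{Proof of the Structure Theorem}
\label{s:proof}
With indices modulo $3$, we have
$$F^\sharp(s)_i=s_i+\min(1+es_i,\ es_{i-1}).$$
In particular, $T\circ\rho=\rho\circ T$ and $u\circ\rho=u$. We first compute a single step.

\begin{lemma}
\label{l:step}
Let $m,b\ge1$ be integers. Then the following hold:
\begin{enumerate}
\item $u(0,0,b)=0$ and $T(0,0,b)=\rho(0,b,1)$.
\item $u(0,m,b)=1$ and $T(0,m,b)=\bigl(0,\ m-1,\ b+\min(eb,em-1)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $eb\ge1$, we have $F^\sharp(0,0,b)=(1,0,b)$, which gives (1). Similarly,
$$F^\sharp(0,m,b)=\bigl(1,\ m,\ b+\min(1+eb,em)\bigr).$$
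The least coordinate is $1$, and (2) follows.
\end{proof}

Next we follow the passage from one vertex to the next.

\begin{lemma}
\label{l:passage}
For every $m\ge1$, there exists an integer $\psi(m)>m^2/4$ such that
$$T^{\circ (m+1)}(0,0,m)=\rho(0,0,\psi(m)).$$
Moreover, $u(T^{\circ i}(0,0,m))=1$ for $1\le i\le m$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:step}, for $1\le i\le m+1$ we have
$$T^{\circ i}(0,0,m)=\rho(0,\ m+1-i,\ b_i),$$
where $b_1=1$ and, for $1\le i\le m$,
\begin{equation}
\label{eq:b}
b_{i+1}=b_i+\min\bigl(eb_i,\ e(m+1-i)-1\bigr)\ \ge\ b_i+\min(b_i,\ m-i).
\end{equation}
The assertion about $u$ follows from Lemma~\ref{l:step} (2). Put $\psi(m):=b_{m+1}$. The increments in \eqref{eq:b} are at least $1$ for $i<m$, so $b_i\ge i$ for $i\le m$. Hence
$$\psi(m)\ge1+\sum_{i=1}^m\min(i,m-i)=1+\lfloor m^2/4\rfloor>m^2/4. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}]
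Let $m_0:=4$ and $m_{j+1}:=\psi(m_j)$. By induction, $m_{j+1}>m_j^2/4\ge m_j$. Statements (1) and (2) follow from Lemma~\ref{l:step} (1) and Lemma~\ref{l:passage}, by induction on $j$.

For all large $j$ we have $m_j\ge8$, and so $m_{j+1}\ge2m_j$. Therefore,
$$n_j=\sum_{i<j}(m_i+1)=O(m_{j-1}),\qquad\text{while}\qquad n_{j+1}>m_j>m_{j-1}^2/4.$$
This proves (3).
\end{proof}

For $d=2$, the recursion \eqref{eq:b} gives $m_j=4,5,7,14,61,\dots$ and $n_j=0,5,11,19,34,96,\dots$.

\subsection{Proof of Theorem \ref{A}}
\label{s:A}
Consider the marked point
$$a=(1,\ 1+t^3,\ t^4),$$
which is positive at the scale $(0,0,4)$.

We check that $a$ is admissible. Let $x$ be a hole of $F_{t_0}$, with $t_0\ne0$. If $x_i=0$, then $0=F_{i+1}(x)=t_0x_{i+1}^d$, so $x_{i+1}=0$, and in turn $x=0$. Hence no coordinate of $x$ vanishes, and $x_{i-1}^e=-t_0x_i^e$ for all $i$. Multiplying these three equations yields $t_0^3=-1$. For such $t_0$, the vector $a(t_0)$ lies in the subspace $\{x_1=0\}$. This subspace is invariant and, as we just saw, it contains no hole.

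By Proposition~\ref{p:formula} and Theorem~\ref{t:structure} (2),
$$\hh_f(a)=4+\sum_{j\ge0}d^{-n_j-1}.$$
The sum up to the index $j$ is a rational number $p_j/q_j$ with $q_j=d^{n_j+1}$, and
$$0<\hh_f(a)-\frac{p_j}{q_j}\le2\,q_j^{-\kappa_j},\qquad\text{where }\ \kappa_j:=\frac{n_{j+1}+1}{n_j+1}.$$
By Theorem~\ref{t:structure} (3), $\kappa_j\to\infty$. So $\hh_f(a)$ is a Liouville number, which proves the theorem for $k=2$.

For $k\ge3$, let
$$\widetilde F:=(F,\ x_3^d,\dots,x_k^d),\qquad \tilde a:=(a,\ 0,\dots,0,\ t).$$
Then $\widetilde F$ defines an endomorphism $\tilde f$ of $\P^k$ which is polynomial in the chart $\{x_k\ne0\}$, and $\tilde a$ lies in that chart. We have
$$\widetilde F^{\circ n}(\tilde a)=(F^{\circ n}(a),\ 0,\dots,0,\ t^{d^n}).$$
Since $u\le1$, the recursion \eqref{eq:depth} gives $\delta_n<d^n$. Also $\deg F^{\circ n}(a)\ge4d^n$. Thus the additional coordinates change neither the degree nor the common factor, and $\hh_{\tilde f}(\tilde a)=\hh_f(a)$. \qed

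\begin{remark}
The same proof shows that every admissible marked point which is positive at the scale $(0,0,4)$ has transcendental height. Positivity at a given scale is a $t$-adically open condition, so the contribution of $t=0$ is constant and irrational near $a$. On $\P^1$, by contrast, local heights are rational at Fatou points \cite{DM}.
\end{remark}

\section{Heights and counter machines}
\label{s:machines}

In \S\ref{s:cycle}, two coordinates of the scale behaved like counters, and the height recorded the times at which one of them reached zero. Here we show that every counter machine can be realized in this way. After fixing conventions in \S\ref{s:counter}, we build the family in \S\ref{s:simulation} and prove Theorem~\ref{B} in \S\ref{s:B}.

\subsection{Counter machines}
\label{s:counter}
A \emph{counter machine} has a finite set $S$ of states and $r\ge1$ counters. A \emph{configuration} is a pair $(\sigma,c)\in S\times\N^r$. Each state $\sigma$ is of one of two kinds:
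\begin{itemize}
\item A \emph{move} comes with a vector $\epsilon_\sigma\in\{-1,0,1\}^r$ and a state $\sigma^+$. It sends $(\sigma,c)$ to $(\sigma^+,c+\epsilon_\sigma)$.
\item A \emph{test} comes with an index $j_\sigma\in\{1,\dots,r\}$ and two states $\sigma^0,\sigma^+$. It sends $(\sigma,c)$ to $(\sigma^0,c)$ if $c_{j_\sigma}=0$, and to $(\sigma^+,c)$ otherwise. For a test we put $\epsilon_\sigma:=0$.
\end{itemize}
A \emph{run} is an infinite sequence of configurations, indexed by $\N$, in which each one is sent to the next. In particular, no counter becomes negative during a run. A configuration $(\sigma,c)$ is a \emph{zero} if $\sigma$ is a test and $c_{j_\sigma}=0$. The \emph{zero times} of a run are the indices of its zeros. A \emph{halting state} is a move $\sigma$ with $\epsilon_\sigma=0$ and $\sigma^+=\sigma$.

We use the classical fact that register machines compute all partial recursive functions \cite[Chapter 11]{Minsky}. Their conditional decrement is a test followed by a move. So, for every recursively enumerable set $W\subset\N$, there is a counter machine with the following property. It has an initial state $\sigma_0$ and a halting state, the configuration $(\sigma_0,(m,0,\dots,0))$ starts a run for every $m\in\N$, and this run reaches the halting state if and only if $m\in W$.

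\subsection{The family of a machine}
\label{s:simulation}
Fix a counter machine and $d\ge5$. We use one variable $x_\sigma$ for each state and one variable $y_j$ for each counter, so that $k+1=\#S+r$. Define
$$M_\sigma:=t^2x_\sigma^{d-1}\ \ \text{for every state},\qquad N_\sigma:=t\,x_\sigma^{d-2}y_{j_\sigma}\ \ \text{for every test}.$$
For $\tau\in S$ and $1\le j\le r$, the components of $F$ are
\begin{align*}
F_\tau&:=t^5x_\tau^d+\sum_{\sigma:\ \sigma^+=\tau}x_\sigma M_\sigma+\sum_{\sigma\text{ test}:\ \sigma^0=\tau}x_\sigma N_\sigma,\\
F_j&:=y_j\Bigl(t^5y_j^{d-1}+\sum_{\sigma}t^{2\epsilon_{\sigma,j}}M_\sigma+\sum_{\sigma\text{ test}}N_\sigma\Bigr).
\end{align*}
Apart from the terms with coefficient $t^5$, all exponents of $t$ lie between $0$ and $4$. Hence $F$ is a positive family of order $5$.

We say that a scale $s$ \emph{encodes} the configuration $(\sigma,c)$ if
$$s_\sigma=0,\qquad s_\tau\ge1\ \text{ for all states }\tau\ne\sigma,\qquad s_j=2c_j\ \text{ for all }j.$$

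\begin{lemma}
\label{l:encode}
If $s$ encodes a configuration $(\sigma,c)$ of a run, then $T(s)$ encodes the next one. Moreover, $u(s)=1$ if $(\sigma,c)$ is a zero, and $u(s)=2$ otherwise.
\end{lemma}

\begin{proof}
Put $\nu:=1$ if $(\sigma,c)$ is a zero, and $\nu:=2$ otherwise. All weights are taken at $s$. The monomial $M_\sigma$ has weight $2$. If $\sigma$ is a test, then $N_\sigma$ has weight $1+2c_{j_\sigma}$, which is $1$ at a zero and at least $3$ otherwise. For $\tau\ne\sigma$, the monomial $M_\tau$ has weight at least $d+1\ge6$, and $N_\tau$ has weight at least $d-1\ge4$.

Consider first the components indexed by states. Among all their monomials, exactly one has weight $\nu$. It is $x_\sigma N_\sigma$ at a zero, and $x_\sigma M_\sigma$ otherwise. It occurs in $F_{\sigma'}$, where $\sigma'$ is the next state. All the others have weight at least $\nu+1$. So $F^\sharp(s)_{\sigma'}=\nu$, and $F^\sharp(s)_\tau\ge\nu+1$ for $\tau\ne\sigma'$.

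Now consider $F_j/y_j$. The least weight of the terms indexed by $\sigma$ is $\nu+2\epsilon_{\sigma,j}$, which is at most $4$. All the other terms have weight at least $4$. Hence
$$F^\sharp(s)_j=\nu+2(c_j+\epsilon_{\sigma,j}).$$
This is at least $\nu$, because the counters stay non-negative. Therefore $u(s)=\nu$, and $T(s)$ encodes $(\sigma',c+\epsilon_\sigma)$.
\end{proof}

Let $R\in\Q[t]$ be the quotient of $\Res F$ by its term of lowest degree. Then $R(0)=1$, and $R$ vanishes at every nonzero root of $\Res F$. To a configuration $(\sigma,c)$ we associate the vector $a_{\sigma,c}$ with coordinates
$$x_\sigma=R,\qquad x_\tau=tR\ \text{ for }\tau\ne\sigma,\qquad y_j=t^{2c_j}.$$

\begin{proposition}
\label{p:machine}
Suppose that $(\sigma,c)$ starts a run whose set of zero times is $Z$. Then
$$\hh_f(a_{\sigma,c})=h(a_{\sigma,c})+\frac3{d-1}+\sum_{n\in Z}d^{-n-1}.$$
\end{proposition}

\begin{proof}
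The polynomials $R$ and $t^{2c_1}$ have no common root, so $a_{\sigma,c}$ is a marked point. It is positive at a scale that encodes $(\sigma,c)$. If $t_0\ne0$ is a root of $\Res F$, then $a_{\sigma,c}(t_0)$ lies in the subspace where all the $x_\tau$ vanish. On this subspace, $F_{t_0}$ acts by $y_j\mapsto t_0^5y_j^d$. Thus $a_{\sigma,c}$ is admissible.

We apply Proposition~\ref{p:formula} with $\ell=5$. By Lemma~\ref{l:encode}, the numerator of the $n$-th term is $4$ for $n\in Z$, and $3$ otherwise.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
\label{s:B}
Choose a recursively enumerable set $W$ that is not recursive, and a machine for $W$ as in \S\ref{s:counter}. Add two counters $b$ and $b'$, both initially zero. In every transition, except the loop at the halting state, insert a copy of the following delay:
\begin{enumerate}
\item Test $b$. If $b\ne0$, add $(-1,1)$ to $(b,b')$ and repeat (1).
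\item Test $b'$. If $b'\ne0$, add $(1,-1)$ to $(b,b')$ and repeat (2).
\item Add $1$ to $b$, and proceed to the original target state.
\end{enumerate}
A delay entered with $(b,b')=(l,0)$ is left with $(b,b')=(l+1,0)$. It contains exactly two zero times, and they are $2l+1$ steps apart.

Let $f$ be the endomorphism of degree $d$ associated to the new machine. Note that $k$ does not depend on $d$. For $m\in\N$, let $a_m$ be the marked point associated to $(\sigma_0,(m,0,\dots,0))$, and let $Z_m$ be the set of zero times of the corresponding run. The point $a_m$ is computable from $m$.

If $m\in W$, then $Z_m$ is finite, and $\hh_f(a_m)$ is rational by Proposition~\ref{p:machine}. If $m\notin W$, then $Z_m$ is infinite and has arbitrarily long gaps. In this case the base $d$ expansion of $\sum_{n\in Z_m}d^{-n-1}$ is not eventually periodic, so $\hh_f(a_m)$ is irrational. An algorithm deciding rationality would therefore decide membership in $W$, which is impossible. \qed

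\section{Growth of Lyapunov exponents}
\label{s:lyapunov}

In this section we prove Theorem~\ref{C}. Write $f_t(w,z)=(p(w),q_w(z))$, where
$$p(w):=t^{-2}(w-t)(w-t^{-1}),\qquad q_w(z):=z^2+wz.$$
The homogeneous part of degree $2$ is $(t^{-2}w^2,z^2+wz)$. It vanishes only at the origin, so $f_t$ extends to an endomorphism of $\P^2(\C)$.

Let $J_p$ be the Julia set of $p$ and $\mu_p$ its measure of maximal entropy. For $w\in J_p$, write $w_n:=p^{\circ n}(w)$. The escape rates in the base and in the fiber over $w$ are
$$g_p:=\lim_{n\to\infty}2^{-n}\log^+|p^{\circ n}|,\qquad g_w:=\lim_{n\to\infty}2^{-n}\log^+|q_{w_{n-1}}\circ\cdots\circ q_{w_0}|.$$
The critical point of $p$ is $c:=(t+t^{-1})/2$, and that of $q_w$ is $-w/2$. Jonsson's formula for the Lyapunov exponents of a polynomial skew product \cite[Theorem 5.3]{Jonsson}, applied after rescaling $w$ to make $p$ monic, gives
\begin{equation}
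\label{eq:jonsson}
L(f_t)=2\log2+g_p(c)+\int g_w(-w/2)\,d\mu_p(w).
\end{equation}
We treat the base in \S\ref{s:base}. In \S\ref{s:fibers}, we show that the scales of the critical orbit in the fibers perform a random walk. Its mean escape rate is computed in \S\ref{s:mean}, and the proof is completed in \S\ref{s:C}. From now on $|t|$ is small.

\subsection{Dynamics in the base}
\label{s:base}
For $\epsilon\in\{-1,1\}$, let $\Delta_\epsilon:=\{|w-t^\epsilon|\le8|t|^2\}$. These two disks are disjoint.

\begin{lemma}
\label{l:base}
The following hold:
\begin{enumerate}
\item $J_p\subset\Delta_1\cup\Delta_{-1}$.
\item For $w\in J_p$, define $\epsilon_n(w)$ by $w_n\in\Delta_{\epsilon_n(w)}$. With respect to $\mu_p$, the signs $\epsilon_0,\epsilon_1,\dots$ are independent and uniformly distributed.
\item $g_p(c)=3\log|t|^{-1}+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta:=\{|w|\le2/|t|\}$. If $p(w)\in\Delta$, then $|w-t|\,|w-t^{-1}|\le2|t|$. One of the two factors is at least $|t^{-1}-t|/2\ge1/(4|t|)$, so the other is at most $8|t|^2$. Hence
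$$p^{-1}(\Delta)\subset\Delta_1\cup\Delta_{-1}\subset\Delta.$$
The closed backward invariant set $\Delta$ must contain $J_p$, and (1) follows.

The two preimages of a point of $\Delta$ have sum $t+t^{-1}$. So one lies in $\Delta_1$ and the other in $\Delta_{-1}$. Since $p^*\mu_p=2\mu_p$, each word of length $n$ in the signs has measure $2^{-n}$. This proves (2).

For $|w|\ge|t|^{-2}$, we have $p(w)=t^{-2}w^2(1+O(t))$ uniformly, and $|p(w)|\ge|w|$. Therefore $g_p(w)=\log|t^{-2}w|+O(t)$ in this region. As $p(c)=-t^{-4}(1-t^2)^2/4$, we obtain
$$g_p(c)=\tfrac12\,g_p(p(c))=3\log|t|^{-1}+O(1). \qedhere$$
\end{proof}

\subsection{Post-scalings along the fibers}
\label{s:fibers}
For $w\in J_p$, consider the critical orbit
$$z_0:=-w/2,\qquad z_{n+1}:=q_{w_n}(z_n).$$
Define integers $v_n$, for $n\ge1$, by
\begin{equation}
\label{eq:walk}
v_1:=2\epsilon_0,\qquad v_{n+1}:=v_n+\min(v_n,\epsilon_n).
\end{equation}
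Thus $v_n$ depends only on $\epsilon_0,\dots,\epsilon_{n-1}$. For $v\in\Z$, write $v^-:=\max(0,-v)$.

\begin{lemma}
\label{l:fibers}
Fix $n\ge1$. As $t\to0$, uniformly in $w\in J_p$,
$$\log^+|z_n|=v_n^-\log|t|^{-1}+O(1).$$
\end{lemma}

\begin{proof}
By Lemma~\ref{l:base} (1), $w_j=t^{\epsilon_j}(1+O(t))$ uniformly. Fix the signs $\epsilon_0,\dots,\epsilon_{n-1}$, for which there are finitely many choices. For $1\le j<n$, the rescaled map
$$\zeta\mapsto t^{-v_{j+1}}q_{w_j}(t^{v_j}\zeta)$$
converges to the transition map
$$\varphi_j(\zeta):=\begin{cases}
\zeta^2,&\text{if }v_j<\epsilon_j,\\
\zeta^2+\zeta,&\text{if }v_j=\epsilon_j,\\
\zeta,&\text{if }v_j>\epsilon_j.
\end{cases}$$
The convergence is locally uniform in $\zeta$, and uniform over the points $w$ with the given signs. Since $z_1=-w^2/4$, we have $t^{-v_1}z_1\to-1/4$. Hence
$$t^{-v_n}z_n\to\varphi_{n-1}\circ\cdots\circ\varphi_1(-1/4).$$
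All three transition maps send $[-1/4,\infty)\setminus\{0\}$ into itself. So the limit is not zero, and the lemma follows.
\end{proof}

\subsection{The mean escape rate}
\label{s:mean}
Given $v\in\Z$, let $V_0:=v$ and $V_{n+1}:=V_n+\min(V_n,\eta_n)$, where the $\eta_n$ are independent uniform signs. If $V_n\le-1$, then $V_{n+1}=2V_n$. If $V_n\ge0$, then $V_{n+1}\ge-1$. In both cases,
$$0\le V_{n+1}^--2V_n^-\le1.$$
So the normalized expectations are non-decreasing, and the limit
$$E(v):=\lim_{n\to\infty}2^{-n}\,\E[V_n^-]$$
exists and satisfies $v^-\le E(v)\le v^-+1$.

\begin{lemma}
\label{l:mean}
We have $E(v)=-v$ for $v\le-1$, and $E(v)=\frac13(2-\sqrt3)^v$ for $v\ge0$.
\end{lemma}

\begin{proof}
For $v\le-1$ we have $V_n=2^nv$, which gives the first assertion. Conditioning on $\eta_0$ yields
$$4E(0)=E(0)+E(-1),\qquad 4E(v)=E(v+1)+E(v-1)\ \text{ for }v\ge1.$$
The first equation gives $E(0)=1/3$. By the second, on $\N$ the function $E$ is a linear combination of $(2-\sqrt3)^v$ and $(2+\sqrt3)^v$. Since $E$ is bounded on $\N$, the latter does not occur.
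\end{proof}

\subsection{Proof of Theorem \ref{C}}
\label{s:C}
Let $r:=2/|t|$, so that $|w|\le r$ on $J_p$. We claim that, for all $w\in J_p$ and $z\in\C$,
$$\bigl|\log^+|q_w(z)|-2\log^+|z|\bigr|\le\log(6r^2).$$
Indeed, if $|z|\ge2r$, then $|z|^2/2\le|q_w(z)|\le3|z|^2/2$. Otherwise, both terms lie between $0$ and $\log(6r^2)$. Summing along the critical orbit, we obtain
$$\bigl|g_w(-w/2)-2^{-n}\log^+|z_n|\bigr|\le2^{-n}\log(6r^2).$$
Note that $\log(6r^2)=2\log|t|^{-1}+O(1)$. Together with Lemma~\ref{l:base} (2) and Lemma~\ref{l:fibers}, this shows that, for each $n\ge1$,
$$\limsup_{t\to0}\left|\frac{1}{\log|t|^{-1}}\int g_w(-w/2)\,d\mu_p(w)-2^{-n}\,\E[v_n^-]\right|\le2^{1-n}.$$
Here the expectation is over independent uniform signs, so it does not depend on $t$.

By \eqref{eq:walk}, $v_1$ equals $2$ or $-2$ with equal probability, independently of the later signs. Hence Lemma~\ref{l:mean} gives
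$$\lim_{n\to\infty}2^{-n}\,\E[v_n^-]=\frac{E(2)+E(-2)}4=\frac14\left(\frac{7-4\sqrt3}3+2\right)=\frac{13}{12}-\frac1{\sqrt3}.$$
Finally, by \eqref{eq:jonsson} and Lemma~\ref{l:base} (3),
$$\lim_{t\to0}\frac{L(f_t)}{\log|t|^{-1}}=3+\frac{13}{12}-\frac1{\sqrt3}=\frac{49}{12}-\frac1{\sqrt3}.$$
This proves Theorem~\ref{C}. \qed

\begin{thebibliography}{KCG94}

\bibitem[BDJ20]{BDJ}
J.~P. Bell, J.~Diller and M.~Jonsson, \emph{A transcendental dynamical degree}, Acta Math. \textbf{225} (2020), 193--225.

\bibitem[CS93]{CS}
G.~S. Call and J.~H. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem[CH08]{CH}
Z.~Chatzidakis and E.~Hrushovski, \emph{Difference fields and descent in algebraic dynamics. I}, J. Inst. Math. Jussieu \textbf{7} (2008), 653--686.

\bibitem[DeM07]{DeMarco}
L.~DeMarco, \emph{The moduli space of quadratic rational maps}, J. Amer. Math. Soc. \textbf{20} (2007), 321--355.

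\bibitem[DF14]{DF}
L.~DeMarco and X.~Faber, \emph{Degenerations of complex dynamical systems}, Forum Math. Sigma \textbf{2} (2014), e6.

\bibitem[DG19]{DG}
L.~DeMarco and D.~Ghioca, \emph{Rationality of dynamical canonical height}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 2507--2540.

\bibitem[DM23]{DM}
L.~DeMarco and N.~M. Mavraki, \emph{Variation of canonical height for Fatou points on $\P^1$}, J. Reine Angew. Math. \textbf{795} (2023), 183--220.

\bibitem[Fav20]{Favre}
C.~Favre, \emph{Degeneration of endomorphisms of the complex projective space in the hybrid space}, J. Inst. Math. Jussieu \textbf{19} (2020), 1141--1183; arXiv:1611.08490.

\bibitem[FG18]{FG}
C.~Favre and T.~Gauthier, \emph{Continuity of the Green function in meromorphic families of polynomials}, Algebra Number Theory \textbf{12} (2018), 1471--1487.

\bibitem[FH14]{FH}
A.~P. Fordy and A.~Hone, \emph{Discrete integrable systems and Poisson algebras from cluster maps}, Comm. Math. Phys. \textbf{325} (2014), 527--584.

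\bibitem[GV25]{GV}
T.~Gauthier and G.~Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{58} (2025).

\bibitem[Ing13]{Ingram}
P.~Ingram, \emph{Variation of the canonical height for a family of polynomials}, J. Reine Angew. Math. \textbf{685} (2013), 73--97.

\bibitem[Jon99]{Jonsson}
M.~Jonsson, \emph{Dynamics of polynomial skew products on $\C^2$}, Math. Ann. \textbf{314} (1999), 403--447.

\bibitem[KN24]{KN}
J.~Kiwi and H.~Nie, \emph{Compactifications and measures for rational maps}, arXiv:2412.19651.

\bibitem[KCG94]{KCG}
P.~Koiran, M.~Cosnard and M.~Garzon, \emph{Computability with low-dimensional dynamical systems}, Theoret. Comput. Sci. \textbf{132} (1994), 113--128.

\bibitem[ML75]{ML}
R.~M. May and W.~J. Leonard, \emph{Nonlinear aspects of competition between three species}, SIAM J. Appl. Math. \textbf{29} (1975), 243--253.

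\bibitem[Min67]{Minsky}
M.~L. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem[Tat83]{Tate}
J.~Tate, \emph{Variation of the canonical height of a point depending on a parameter}, Amer. J. Math. \textbf{105} (1983), 287--294.

\end{thebibliography}

\end{document}
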